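\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbf F}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Hypergeometric identities for associators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Infinite families of relations between multiple zeta values are often found by writing a generating series as a hypergeometric integral and applying a classical identity to it. Such a proof is analytic. It does not show that the relations are motivic, or that they hold for the coefficients of an arbitrary associator.

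The best known example is the formula for $\zeta(2^a,3,2^b)$, proved by Zagier \cite{Z} and again by Li \cite{L}. Brown \cite{B} lifted it to motivic multiple zeta values using the coaction. Terasoma \cite{T} treated it for associators by rebuilding the formulas of Selberg and Dixon in his $\Phi$-cohomology. The Deligne--Drinfeld conjecture is now a theorem (\cite{O}, see also \cite{W}, \cite{H}), so a relation is motivic exactly when it holds for all associators. That theorem does not say which analytic identities have this property.

In this paper we show that identities between hypergeometric integrals, viewed as functions of the exponents, need not be lifted one at a time. Every such identity is motivic modulo finitely many relations between constants, whatever its proof. The weight of these constants is at most the dimension of the integrals.

Let $s=(s_1,\dots,s_m)$. A \emph{Selberg integral} of dimension $d$ is a function
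\begin{equation}\label{selberg}
I(s)=\int_{0<x_1<\dots<x_d<1}f_1^{s_1}\cdots f_m^{s_m}\,\omega .
\end{equation}
Here the $f_i$ are Laurent monomials in $x_j$, $1-x_j$ and $x_j-x_l$ $(l<j)$, and $\omega$ is a regular $d$-form on $\mathcal M_{0,d+3}$ over $\Q$. A boundary divisor of $\overline{\mathcal M}_{0,d+3}$ is \emph{resonant} if every $f_i$ has order zero along it. It is a \emph{facet} if it bounds the domain of integration. We assume that $\omega$ has no pole along a resonant facet. The other divergences are regularized.

Let $r_+$ be the largest number of resonant polar divisors of $\omega$ with a common point, and $r_-$ the largest number of resonant facets with a common point. We put
$$
\rho(I)=\tfrac12(r_++r_-)\le d .
$$
For a product of Selberg integrals, $\dim$ and $\rho$ are the sums over the factors. The expansion of $I$ at $s=0$ has a natural motivic lift $I^{\mathfrak m}$. An associator $(\mu,\Phi)$ specializes it to a series $I_\Phi$ (see \S\ref{cint} and \S\ref{reg}). Our main result is the following.

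\begin{theorem}\label{main}
Let $F=\sum_\alpha p_\alpha(s)I_\alpha(s)$ be a finite sum, where $p_\alpha\in\C[s]$ and each $I_\alpha$ is a product of Selberg integrals. Suppose that $F$ vanishes identically.
\begin{enumerate}
\item Assume that every factor of every $I_\alpha$ has $\rho\le\kappa$. Then $F_\Phi=0$ for every associator with $\mu=2\pi i$ whose coefficients of weight $\le\kappa$ agree with those of $\Phi_{KZ}$.
\item Assume that $\rho(I_\alpha)\le\kappa$ for all $\alpha$. Assume also that $F$ is \emph{homogeneous}: the forms are logarithmic, each $p_\alpha\in\Q[s]$ is homogeneous, and $\deg p_\alpha-\dim I_\alpha$ does not depend on $\alpha$. Then $F_\Phi=0$ for every associator which satisfies, for each $n\le\kappa$, the $\Q$-linear relations between the real multiple zeta values of weight $n$.
\end{enumerate}
\end{theorem}

This has the following unconditional consequences.

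\begin{corollary}\label{cor}
Let $F$ be an identically vanishing sum as in Theorem \ref{main}.
\begin{enumerate}
\item If all factors have $\rho<3$, then $F_\Phi=0$ for all associators with $\mu=2\pi i$.
\item If $F$ is homogeneous and all $\rho(I_\alpha)<5$, then $F^{\mathfrak m}=0$, and $F_\Phi=0$ for all associators. This applies whenever $F$ is homogeneous and all $\dim I_\alpha\le4$.
\item Suppose that all factors have $\rho\le\kappa$ and that $F^{\mathfrak m}$ is a power series. If one of its coefficients is a combination of motivic multiple zeta values of a single weight $n>\kappa$, then it vanishes modulo products.
\end{enumerate}
\end{corollary}

The method is not special to moduli spaces. In \S\ref{mellin} we consider integrals $\int_\delta f^s\omega$ on an arbitrary pair $(X,B)$ over a field $k\subset\overline\Q$, and call them \emph{Mellin integrals}. For these we prove a relative form of the period conjecture.

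\begin{theorem}\label{general}
Let $F=\sum_\alpha p_\alpha(s)I_\alpha(s)$, where $p_\alpha\in k[s]$ and the $I_\alpha$ are Mellin integrals over $k$. Suppose that $F$ vanishes identically. Let $L$ be a Kummer local system as in \S\ref{constants}, and let $W$ be the Nori motive
$$
W=\bigoplus_\alpha H^{\dim X_\alpha}(X_\alpha,B_\alpha;f_\alpha^*L).
$$
Then $F^{\mathfrak m}$ vanishes at every complex point of the period torsor which satisfies the $k$-linear relations between the numerical periods of $W$. In particular, if these finitely many relations are motivic, then $F^{\mathfrak m}=0$.
\end{theorem}

\begin{corollary}\label{curves}
Every $\overline\Q[s]$-linear identity between Mellin integrals of dimension $\le1$ over $\overline\Q$ is motivic.
\end{corollary}

Theorem \ref{general} is an analogue for difference equations of Ayoub's theorem \cite{Ay} on periods of algebraic families. The proof has two steps. First, by the contiguity relations, an identity gives a perverse subsheaf of a motivic sheaf on a torus. Second, we show that the motivic Galois group moves such subsheaves only through its action on $W$. The second step is modelled on the normality of geometric monodromy \cite{An}, \cite{J}, and on its version for convolution in Katz's book \cite{K}. The fibre functors are those of Gabber--Loeser \cite{GL} and Loeser--Sabbah \cite{LS}. Motivic expansions of hypergeometric integrals were studied by Brown and Dupont \cite{BD}.

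The results have two limits. The hypothesis on $\Phi$ in Theorem \ref{main}~(2) cannot be dropped without proving that all relations of fixed weight are motivic, since a relation of weight $n$ is itself a homogeneous identity with $f_i=1$ and $\rho\le n$. Also, our exponents are rational linear forms in the parameters. We prove nothing about identities which hold only on an irrational subspace.

\begin{notation}
We write $\T=\mathbf G_m^m$, with coordinates $u_1,\dots,u_m$. We put $\Lambda=\Q[T_1^{\pm1},\dots,T_m^{\pm1}]$ and embed it in $\Q[[\tau_1,\dots,\tau_m]]$ by $T_i=e^{\tau_i}$. The fraction field of $\C[[\tau]]$ is denoted by $\F$. Associators have complex coefficients and $\mu\ne0$.
\end{notation}

\section{Mellin integrals and contiguity relations}

In this section we recall the classical theory. No motives are used.

\subsection{Mellin integrals}\label{mellin}
Let $X$ be a smooth quasi-projective variety of dimension $d$ over $k$, and $B\subset X$ a simple normal crossing divisor. Let $f:X\to\T$ be a morphism and $\omega$ a regular $d$-form on $X$. We put
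$$
\widetilde X=\{(x,\xi)\in X(\C)\times\C^m\mid f(x)=e^\xi\},
$$
and define $\widetilde B$ in the same way. The element $T_i$ acts on $\widetilde X$ by $\xi_i\mapsto\xi_i+2\pi i$.

\begin{definition}
For $\delta\in H_d(\widetilde X,\widetilde B;\Q)\otimes_\Lambda\operatorname{Frac}\Lambda$, the Mellin integral is the meromorphic function
$$
I(s)=\int_\delta e^{s\cdot\xi}\,\omega ,
$$
where $T_i$ is evaluated at $e^{2\pi is_i}$.
\end{definition}

A product of Mellin integrals is a Mellin integral on the product of the pairs, and the constant $1$ is the integral over a point. So every polynomial relation between Mellin integrals can be written as a linear one.

Let $\mathcal L$ be the local system of free $\Lambda$-modules of rank one on $\T(\C)$ spanned by the branches of $u^{-s}$. We put
$$
\Log_N=\mathcal L\otimes_\Lambda\Q[[\tau]]/(\tau)^N .
$$
With $\tau=2\pi is$, the sheaf $\Log_N\otimes\C$ consists of the horizontal sections of
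\begin{equation}\label{nabla}
\nabla=d+\sum_i s_i\frac{du_i}{u_i}\qquad\text{on }\mathcal O_\T[s]/(s)^N .
\end{equation}
The form $\omega$ defines classes in $H^d(X,B;f^*\Log_N)\otimes\C$, compatible as $N$ varies. Their limit pairs with $\delta$ to give the expansion of $I(s)$ at $s=0$.

\subsection{Mellin transform of perverse sheaves}
For a complex perverse sheaf $P$ on $\T$ we put
$$
V(P)=H^0(\T,P\otimes\mathcal L)\otimes_{\Lambda\otimes\C}\F .
$$
For $\chi\in(\C^\times)^m$, let $L_\chi$ be the specialization of $\mathcal L$ at $T=\chi$. Let $Z(P)$ be the set of $\chi$ such that $H^i(\T,P\otimes L_\chi)\ne0$ for some $i\neq0$.

\begin{proposition}\label{classical}
\begin{enumerate}
\item The set $Z(P)$ is a proper Zariski closed subset. The functor $V$ is exact, and $\dim_\F V(P)=\dim_\C H^0(\T,P\otimes L_\chi)$ for $\chi\notin Z(P)$.
\item Let $\mathcal M$ be the space of global sections of the regular holonomic $\mathcal D$-module corresponding to $P$. Let $s_i$ act on it by $-u_i\partial/\partial u_i$. Then the comparison map induces a functorial isomorphism
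$\mathcal M\otimes_{\C[s]}\F\simeq V(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The complex $R\Gamma(\T,P\otimes\mathcal L)$ is perfect over $\Lambda\otimes\C$, and it lies in degrees $\le0$ by Artin vanishing. Its derived specializations compute the cohomology of $P\otimes L_\chi$ and of $P\otimes\Log_N$. The assertion on $Z(P)$ is the generic vanishing theorem \cite{GL}; see \cite{LMW} for complex coefficients. It shows that the cohomology in negative degrees is torsion. Hence $V$ is exact, and both dimensions in (1) equal the Euler characteristic of $P$.

The algebraic de Rham complex for (\ref{nabla}) gives
$$
\mathcal M/(s)^N\mathcal M=H^0(\T,P\otimes\Log_N)=H^0(\T,P\otimes\mathcal L)\otimes\C[[\tau]]/(\tau)^N .
$$
The map in (2) is obtained by passing to the limit. It is surjective by Nakayama's lemma. By the theorem of Loeser and Sabbah (\cite{LS}, see also \cite{BBKP}), the dimension of $\mathcal M\otimes_{\C[s]}\C(s)$ is the Euler characteristic of $P$. So the map is bijective.
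\end{proof}

For any bounded constructible complex $C$, perverse truncation and (1) give
\begin{equation}\label{limit}
\Big(\varprojlim_N H^0(\T,C\otimes\Log_N)\Big)\otimes_{\C[[\tau]]}\F\simeq V({}^pH^0C).
\end{equation}

\subsection{The subsheaf attached to an identity}\label{subsheaf}
From now on we fix a sum $F=\sum_\alpha p_\alpha(s)I_\alpha(s)$ of Mellin integrals, with $p_\alpha\in\C[s]$. Let $j_\alpha:X_\alpha-B_\alpha\to X_\alpha$ be the inclusion and $d_\alpha=\dim X_\alpha$. We put
$$
C=\bigoplus_\alpha Rf_{\alpha*}j_{\alpha!}\Q[d_\alpha],\qquad K={}^pH^0C,\qquad V=V(K_\C).
$$
By (\ref{limit}), the cycles $\delta_\alpha$ define an $\F$-linear form $\delta:V\to\F$. The module corresponding to $K_\C$ is
$$
\mathcal M=\bigoplus_\alpha\mathbf H^{d_\alpha}\Big(X_{\alpha,\C},\ \Omega^\bullet(\log B_\alpha)(-B_\alpha)[s],\ d+\sum_i s_i\,d\log f_{\alpha,i}\Big).
$$
This is the usual computation of a direct image through the graph of $f_\alpha$, applied to $X_\alpha$ and to the strata of $B_\alpha$. For $\nu\in\Z^m$, the function $u^\nu$ acts by
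$$
p(s)[\omega]\mapsto p(s+\nu)[f^\nu\omega].
$$
We put $\eta=\sum_\alpha p_\alpha(s)[\omega_\alpha]\in\mathcal M$, and write $c_0:\mathcal M\to V$ for the comparison map.

\begin{proposition}\label{contiguity}
Let $N\subset K_\C$ be the perverse subsheaf corresponding to the $\mathcal D$-submodule generated by $\eta$.
\begin{enumerate}
\item The space $V(N)$ is spanned by the vectors $c_0(u^\nu\eta)$, $\nu\in\Z^m$.
\item If $N'\subset K_\C$ is a perverse subsheaf and $c_0(\eta)\in V(N')$, then $V(N)\subset V(N')$.
\item If $F=0$, then $\delta(V(N))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The submodule is spanned over $\C[s]$ by the $u^\nu\eta$, so (1) follows from Proposition \ref{classical}~(2). In (2), the same proposition shows that the image of $\eta$ in the module of $K_\C/N'$ is killed by some polynomial $p(s)\ne0$. The image of $u^\nu\eta$ is then killed by $p(s+\nu)$, and so $c_0(u^\nu\eta)\in V(N')$. Finally, $\delta(c_0(u^\nu\eta))$ is the expansion of $F(s+\nu)$ at $s=0$, which gives (3).
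\end{proof}

\section{Motives and associators}

\subsection{Perverse Nori motives}
We use the following results of Ivorra--Morel \cite{IM}, Terenzi \cite{Te} and Tubach \cite{Tu}.
\begin{enumerate}
\item[(N1)] For a quasi-projective variety $Y$ over $k$ there is an abelian category $\mathrm M(Y)$ with a faithful exact functor to rational perverse sheaves on $Y(\C)$. The categories $D^b\mathrm M(Y)$ have the six operations. These commute with the Betti realization, and with a realization functor from constructible Voevodsky motives. The category $\mathrm M(\operatorname{Spec}k)$ is the category of Nori motives.
\item[(N2)] Every object of $\mathrm M(Y)$ has a finite weight filtration. The perverse sheaves underlying its graded pieces are semisimple.
\end{enumerate}
In particular $K$ is an object of $\mathrm M(\T)$.

Let $G$ be the Galois group of Nori motives for the Betti realization, and $\mathcal P$ the $k$-algebra of motivic periods \cite{HM}. A complex point $c$ of the period torsor $\operatorname{Spec}\mathcal P$ is a functorial tensor isomorphism
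$$
c:M_{dR}\otimes_k\C\simeq M_B\otimes_\Q\C .
$$
The group $G(\C)$ acts simply transitively on these points, and integration gives the point $c_0$. The algebra $\mathcal P$ is reduced and countable. So an element which vanishes at all complex points is zero.

\subsection{Associators}\label{assoc}
In this subsection $k=\Q$. Let $\mathrm{MT}(\Z)$ be the category of mixed Tate motives over $\Z$. Its Hodge realization is fully faithful, with image stable under subobjects \cite{DG}. The same therefore holds for its Nori realization. Thus $G$ surjects onto the Galois group $G_\Z=U\rtimes\mathbf G_m$ of $\mathrm{MT}(\Z)$.

The de Rham realization of $\mathrm{MT}(\Z)$ is graded by the subspaces $F^n\cap W_{2n}$. Let $\gamma_\lambda$ be the automorphism acting by $\lambda^n$ in degree $n$. Let $\mathcal H=\bigoplus\mathcal H_n$ be the algebra of motivic multiple zeta values, and $\mathbb L$ the motivic version of $2\pi i$. We have $\mathbb L^2=-24\,\zeta^{\mathfrak m}(2)$. We use two theorems.
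\begin{enumerate}
\item[(A1)] (Brown \cite{B}.) There is an isomorphism $\mathcal H\simeq\mathcal O(U_{dR})\otimes\Q[\zeta^{\mathfrak m}(2)]$ of graded algebras with an action of the de Rham form $U_{dR}$ of $U$.
\item[(A2)] (\cite{B} with \cite{O}, \cite{W} or \cite{H}.) Evaluation of $\mathbb L$ and of the motivic associator identifies the complex points of the period torsor of $\mathrm{MT}(\Z)$ with the associators $(\mu,\Phi)$.
\end{enumerate}
The point $c_0$ restricts to $(2\pi i,\Phi_{KZ})$. The associators with $\mu=2\pi i$ form its orbit under $U(\C)$.

Choose a cocharacter $h$ of $G_\C$ which splits the weight filtration, for example Deligne's splitting. Then $\Lie U_\C=\prod_{j\ge3}\mathfrak u_j$, where $\mathfrak u_j$ lowers weights by $2j$. We give the coordinates on $\mathfrak u_j$ degree $j$.

\begin{lemma}\label{lift}
\begin{enumerate}
\item There is a linear lifting $x\mapsto\tilde x$ from $\Lie U_\C$ to $\Lie G_\C$ such that $\tilde x$ lowers weights by $2j$ for $x\in\mathfrak u_j$. The map $G(\C)\to G_\Z(\C)$ is surjective.
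\item The functions $x\mapsto p(\exp(x)c_0)$, for $p\in\bigoplus_{n\le\kappa}\mathcal H_n\otimes\C$, are exactly the polynomials of degree $\le\kappa$ on $\Lie U_\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surjection $\Lie G_\C\to\Lie(G_\Z)_\C$ commutes with $h$, so it has a graded section. An element which lowers weights is pronilpotent and can be exponentiated. Since $G_\Z(\C)$ is generated by $U(\C)$ and the image of $h$, we get (1).

Conjugation by $c_0$ identifies $U_{dR}$ with $U$ over $\C$, and it preserves the weight filtrations on the rings of functions. These filtrations are stable under translation. So (2) follows from (A1).
\end{proof}

\subsection{Motivic Mellin integrals}\label{cint}
The Kummer motive on $\T$ is the extension of $\Q(0)$ by $\Q(1)^m$ given by the units $u_1,\dots,u_m$. Its symmetric powers form the motivic logarithm (see \cite{HK}). This is a projective system of modules over $\prod_j\operatorname{Sym}^j(\Q(1)^m)$. With the appropriate sign convention, its Betti realization is $(\Log_N)_N$ and its de Rham realization is (\ref{nabla}). The $\tau_i$ form a Betti basis of $\Q(1)^m$, and the $s_i$ form a de Rham basis. A point $c$ sends $s_i$ to $\tau_i/\mu$, where $\mu=\mathbb L(c)$.

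The groups $M_N=H^d(X,B;f^*\Log_N)$ therefore form a projective system of Nori motives. The form $\omega$ gives a class in its de Rham realization. The cycle $\delta$ gives a linear form on its Betti realization.

\begin{definition}
For a point $c$ of the period torsor we put
$$
I_c(s)=\delta(c[\omega])\big|_{\tau=\mu s}.
$$
The value at the universal point is denoted by $I^{\mathfrak m}$. We define $F_c$ and $F^{\mathfrak m}$ by linearity over $\C[s]$.
\end{definition}

After the denominator of $\delta$ is cleared, $I^{\mathfrak m}$ is a power series over $\mathcal P$. The series $I_{c_0}$ is the expansion of $I$. Kummer classes are additive, so the K\"unneth formula gives $(II')_c=I_cI'_c$.

For $P\in\mathrm M(\T)$, the group $G(\C)$ acts on $V(P_\C)$ through the motives $H^0(\T,P\otimes\Log_N)$. The action is semilinear, since $G$ rescales $\tau$. It is functorial in $P$ and compatible with (\ref{limit}).

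\section{Galois action on subsheaves}

\subsection{The motive of constants}\label{constants}
Let $\mathcal C$ be the category of complex perverse sheaves on $\T$ all of whose simple constituents occur in some ${}^pH^iC_\C$. Let $Z$ be the union of the sets $Z(P)$ over these finitely many constituents. It is a proper closed subset of $(\C^\times)^m$. It is stable under $\operatorname{Aut}(\C)$, because $C$ has rational coefficients.

Choose $\chi\notin Z$ of finite order $e$. All its conjugates $\chi'$ also lie outside $Z$. The sum of the $L_{\chi'}$ is the complexification of a motivic local system $L$. Indeed, $L$ is a direct summand of the direct image of $\Q$ under $u\mapsto u^e$. We put
$$
W(P)=H^0(\T,P\otimes L).
$$
By Proposition \ref{classical}, the functor $W$ is exact on $\mathcal C$, and
\begin{equation}\label{same}
W(P)=0\iff V(P)=0\qquad(P\in\mathcal C).
\end{equation}
If $P$ is motivic, then $W(P)$ is a Nori motive. The motive $W=W(K)$ is the one in Theorem \ref{general}. We write $W_\C$ for its complex Betti realization.

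\subsection{Descent}
The subsheaf $N$ of Proposition \ref{contiguity} need not be motivic. The next lemma shows that a subsheaf generated by an invariant vector is motivic.

\begin{lemma}\label{descent}
Let $P\in\mathrm M(\T)$ with $P_\C\in\mathcal C$, and let $v$ be a $G$-invariant vector of $W(P)$. Let $P'$ be the smallest subobject of $P$ in $\mathrm M(\T)$ with $v\in W(P')$. Then $P'_\C$ is contained in every complex perverse subsheaf $S\subset P_\C$ with $v\in W(S)$.
\end{lemma}

\begin{proof}
Since $W$ is exact, the subobjects whose $W$ contains $v$ are closed under intersection. So $P'$ exists, and we may assume $S\subset P'_\C$. Suppose that $S\neq P'_\C$.

Let $Q$ be the sum of the weight graded pieces of $P'$. By (N2), every simple quotient of $P'_\C/S$ embeds in $Q_\C$. So there is a nonzero morphism $\varphi:P'_\C\to Q_\C$ which kills $S$. It satisfies $W(\varphi)(v)=0$.

Consider the Nori motive $H=H^0(\T,\mathcal Hom(P',Q))$. Its Betti realization is the space of morphisms between the underlying perverse sheaves. Negative Ext groups of perverse sheaves vanish, so adjunction gives an evaluation morphism $H\otimes P'\to Q$ in $\mathrm M(\T)$. Since $v$ is invariant, the map
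$$
H\to W(Q),\qquad\psi\mapsto W(\psi)(v)
$$
is a morphism of motives. Its kernel $H'$ is nonzero, because $\varphi\in H'_B\otimes\C$.

Let $P''$ be the kernel of the induced morphism $P'\to Q\otimes H'^\vee$. It is a proper subobject of $P'$, and $v\in W(P'')$ by exactness. This contradicts the choice of $P'$.
\end{proof}

We apply the lemma to the identity map of $W$.

\begin{proposition}\label{key}
There is a $G(\C)$-stable $\F$-subspace $\mathcal B\subset\Hom_\C(W_\C,V)$ with the following properties. Here $\mathcal BE$ denotes the span of the vectors $b(w)$ with $b\in\mathcal B$ and $w\in E$.
\begin{enumerate}
\item For every subspace $E\subset W_\C$ there is a perverse subsheaf $S_E\subset K_\C$ with $V(S_E)=\mathcal BE$.
\item For every perverse subsheaf $S\subset K_\C$ we have $V(S)=\mathcal B\,W(S)$.
\end{enumerate}
In particular, $g\,V(S)=\mathcal B\,(g\,W(S))$ for all $g\in G(\C)$.
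\end{proposition}

\begin{proof}
Take $P=K\otimes W^\vee$ and $v=\mathrm{id}\in W\otimes W^\vee=W(P)$. Let $P'$ be as in Lemma \ref{descent}, and put
$$
\mathcal B=V(P'_\C)\subset V\otimes W_\C^\vee .
$$
This space is $G(\C)$-stable because $P'$ is motivic. Let $S_E$ be the image of the evaluation map $P'_\C\otimes E\to K_\C$. Exactness of $V$ gives (1). Exactness of $W$ gives $W(S_E)\supset E$, since $\mathrm{id}\in W(P')$.

Now let $S$ be given, and put $E=W(S)$. Consider the morphism
$$
K_\C\otimes W_\C^\vee\to(K_\C/S)\otimes E^\vee .
$$
The induced map on $W$ kills $\mathrm{id}$. By Lemma \ref{descent} its kernel contains $P'_\C$, which means that $S_E\subset S$. Since $W(S_E)\supset W(S)$, we have $W(S/S_E)=0$. Hence $V(S)=V(S_E)$ by (\ref{same}), which is (2).
\end{proof}

\subsection{The relative period conjecture}
Suppose that $F=0$. Let $\Sigma$ be the set of complex points $c$ of the period torsor such that
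\begin{equation}\label{sigma}
\delta\big(c(u^\nu\eta)\big)=0\qquad\text{for all }\nu\in\Z^m .
\end{equation}
It contains $c_0$, and $F_c=0$ for every $c\in\Sigma$. If all $p_\alpha$ lie in $k[s]$, the equations (\ref{sigma}) say that certain elements of $\mathcal P$ vanish at $c$. In that case $\Sigma$ is stable under $\operatorname{Aut}(\C/k)$.

With $N$ as in Proposition \ref{contiguity}, we put
$$
E=W(N),\qquad E'=\{w\in W_\C\mid\delta(\mathcal Bw)=0\}.
$$

\begin{proposition}\label{locus}
For $g\in G(\C)$, the point $gc_0$ belongs to $\Sigma$ if and only if $gE\subset E'$.
\end{proposition}

\begin{proof}
By Proposition \ref{contiguity}~(1), we have $gc_0\in\Sigma$ if and only if $\delta(g\,V(N))=0$. By Proposition \ref{key}, $g\,V(N)=\mathcal B(gE)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal P(W)\subset\mathcal P$ be the finite dimensional $k$-space spanned by the motivic periods of $W$. Let $J\subset\mathcal P(W)\otimes_k\C$ be the subspace of elements vanishing on $\Sigma$. By Proposition \ref{locus}, the set $\Sigma$ is cut out by the functions
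$$
c\mapsto\langle w^*,c\,c_0^{-1}w\rangle,\qquad w\in E,\quad w^*\in E'^\perp .
$$
These belong to $J$, so $\Sigma$ is the zero set of $J$.

The space $J$ is stable under $\operatorname{Aut}(\C/k)$, so it is spanned by elements of $\mathcal P(W)$. These elements vanish at $c_0$. They are therefore $k$-linear relations between the numerical periods of $W$. A point satisfying all such relations lies in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Here $W$ is a direct summand of a sum of motives $\Q(0)$ and $H^1(Y,D)$, with $Y$ a curve and $D$ a finite set. Huber and W\"ustholz \cite{HW} proved that all $\overline\Q$-linear relations between the periods of such motives follow from bilinearity and functoriality. Thus they hold at every point of the torsor.
\end{proof}

\section{Selberg integrals}

In this section and the next, $k=\Q$.

\subsection{Regularization}\label{reg}
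Consider the integral (\ref{selberg}). For a boundary divisor $D$ put
$$
h_D(s)=\sum_is_i\operatorname{ord}_Df_i .
$$
Then $D$ is resonant exactly when $h_D=0$. Let $D^{\rm nr}$ be the union of the non-resonant divisors, and $A$ the union of the resonant polar divisors of $\omega$. We put
$$
X=\overline{\mathcal M}_{0,d+3}-(D^{\rm nr}\cup A),
$$
and let $B\subset X$ be the union of the resonant facets. Then $\omega$ is regular on $X$, and the $f_i$ are units on $X$ over $\Z$.

The closure of the domain of integration is a manifold with corners which meets only the facets. We replace a collar of each non-resonant facet $D$ by $(e^{2\pi ih_D}-1)^{-1}$ times a tube around $D$, and use the real branch of $\log f$. This is the standard regularization of twisted cycles \cite{AK}. It gives a cycle $\delta$ as in \S\ref{mellin}, and we take $\int_\delta$ as the meaning of (\ref{selberg}). It agrees with the ordinary integral wherever that converges.

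\begin{proposition}
The motives $M_N=H^d(X,B;f^*\Log_N)$ belong to $\mathrm{MT}(\Z)$.
\end{proposition}

\begin{proof}
The Voevodsky motive of $(X,B)$ with coefficients in $f^*\Log_N$ is an iterated extension of Tate twists of the motive of $(X,B)$. The latter is mixed Tate, because the closed boundary strata are products of spaces $\overline{\mathcal M}_{0,n}$. So $M_N$ is a mixed Tate motive over $\Q$.

The boundary has relative normal crossings over $\Z$. The $\ell$-adic sheaf $f^*\Log_N$ is lisse on $X$ over $\Z[1/\ell]$, and it is tame along the boundary. Hence the $\ell$-adic realization of $M_N$ is unramified at all primes $p\neq\ell$. By the criterion of \cite[\S1]{DG}, $M_N$ is unramified at every prime.
\end{proof}

Thus $I_c$ depends only on the restriction of $c$ to $\mathrm{MT}(\Z)$. By (A2) this restriction is an associator $(\mu,\Phi)$, and we write $I_\Phi=I_c$.

\subsection{Weights}
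When the $I_\alpha$ are products of Selberg integrals, we put one more condition on $\chi$. The monodromy of $f^*L_\chi$ must be nontrivial around every non-resonant divisor of every factor. This excludes a proper closed subset, and the conjugates of $\chi$ then have the same property.

\begin{lemma}\label{weights}
For a Selberg integral, or a product of Selberg integrals, the weights of $H^i(X,B;f^*L)$ lie in $[\,i-r_-,\ i+r_+\,]$. This is an interval of length $2\rho$.
\end{lemma}

\begin{proof}
For a product we work on the product of the compactifications, where $r_+$ and $r_-$ are the sums over the factors. Let $Y$ be the complement of $D^{\rm nr}$ in a nonempty intersection of $p$ components of $A$ and $q$ resonant facets. We have $p\le r_+$ and $q\le r_-$.

Each $f^*L_{\chi'}$ has nontrivial monodromy around every component of $\overline Y\cap D^{\rm nr}$. So its extension by zero to $\overline Y$ equals its derived direct image. Therefore $H^n_c(Y,f^*L)=H^n(Y,f^*L)$, and this group is pure of weight $n$.

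By the restriction and residue sequences, $H^i(X,B;f^*L)$ is an iterated extension of subquotients of the groups $H^{i-p-q}(Y,f^*L)(-p)$. These have weight $i+p-q$.
\end{proof}

\section{Hypergeometric identities for associators}

\subsection{Proof of the main theorem}
The equations (\ref{sigma}) now involve only objects of $\mathrm{MT}(\Z)$. By Lemma \ref{lift}~(1), every associator lifts to a point of the full period torsor. So we regard $\Sigma$ as a set of associators.

\begin{proof}[Proof of Theorem \ref{main}]
(1) Write $\Phi=\exp(x)c_0$ with $x=\sum x_j$, $x_j\in\mathfrak u_j$. By Lemma \ref{lift}~(2), the hypothesis on $\Phi$ means that $x_j=0$ for $j\le\kappa$. So $\tilde x$ lowers weights by more than $2\kappa$. By Lemma \ref{weights}, it acts by zero on each group $H^i(X,B;f^*L)$ attached to a factor.

The pull back of $L$ under multiplication $\T\times\T\to\T$ is a direct summand of $L\boxtimes L$. By the K\"unneth formula, $W$ is therefore a direct summand of a sum of tensor products of these groups. Hence $\exp(\tilde x)$ acts trivially on $W_\C$. Since $c_0\in\Sigma$, Proposition \ref{locus} gives $E\subset E'$, and then $\Phi\in\Sigma$.

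(2) We may assume that $\kappa$ is replaced by its integer part $n$ in the hypothesis on $\Phi$. The proof has three steps.

\emph{Step 1: $\Sigma$ is stable under the rescalings $c\mapsto c\gamma_\lambda$.}
The weights of $M_N$ are at most $2d$, and the class of a logarithmic $d$-form lies in $F^d$. So this class has degree $d$. The variables $s_i$ have degree $-1$. Since $F$ is homogeneous, $\eta$ is an eigenvector of $\gamma_\lambda$.

Let $g\in G(\C)$ be a lift of $c_0\gamma_\lambda c_0^{-1}$. By Proposition \ref{key}, we have $g\,V(N)=V(S_{gE})$. This space contains $c_0(\gamma_\lambda\eta)$, which is a nonzero multiple of $c_0(\eta)$. By Proposition \ref{contiguity}~(2) it contains $V(N)$. Comparing dimensions, we get $g\,V(N)=V(N)$.

If $c=g_1c_0$ lies in $\Sigma$, then $\delta(g_1g\,V(N))=\delta(g_1V(N))=0$. Hence $c\gamma_\lambda=g_1gc_0$ lies in $\Sigma$.

\emph{Step 2: $\Sigma$ is cut out by equations of weight $n$.}
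By Proposition \ref{locus}, the point $\exp(x)c_0$ lies in $\Sigma$ if and only if
$$
\langle w^*,\exp(\tilde x)w\rangle=0\qquad(w\in E,\ w^*\in E'^\perp).
$$
The motive $W$ is a direct sum indexed by $\alpha$, and the weights of each summand lie in an interval of length $\le2\kappa$. So these functions are polynomials of degree $\le n$ in $x$. By Lemma \ref{lift}~(2), each of them is induced by a sum $\sum_{j\le n}q_j$ with $q_j\in\mathcal H_j\otimes\C$. Consider
$$
\sum_{j\le n}q_j\Big(\frac{\mathbb L}{2\pi i}\Big)^{n-j}\in(\mathcal H_n+\mathbb L\mathcal H_{n-1})\otimes\C .
$$
This element is homogeneous, and it has the same values on $\mu=2\pi i$. Every associator can be rescaled to one with $\mu=2\pi i$. By Step 1, these elements therefore cut out $\Sigma$.

\emph{Step 3: the equations are relations between real multiple zeta values.}
Let $J$ be the space of all elements of $(\mathcal H_n+\mathbb L\mathcal H_{n-1})\otimes\C$ which vanish on $\Sigma$. Its zero set is $\Sigma$. Since $\Sigma$ is stable under $\operatorname{Aut}(\C)$, the space $J$ is spanned by elements $q+\mathbb Lq'$ with $q\in\mathcal H_n$ and $q'\in\mathcal H_{n-1}$.

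Such an element vanishes at $c_0$. Taking real and imaginary parts, we find $q(c_0)=q'(c_0)=0$. By hypothesis $q$ and $q'$ vanish at $\Phi$. Therefore $\Phi\in\Sigma$, and $F_\Phi=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
All associators with $\mu=2\pi i$ agree in weights $\le2$, which gives (1). For $n\le4$ the space $\mathcal H_n$ has dimension at most one, and the period map is injective on it. So the hypothesis of Theorem \ref{main}~(2) holds for every associator, which gives (2).

For (3), let $q\in\mathcal H_n\otimes\C$ be the coefficient. It vanishes at $c_0$, so it is zero if $n\le2$. Let $n\ge3$, and let $x\in\Lie U_{dR}$ have degree $n$. The point $c_0\exp(x)$ agrees with $c_0$ in weights $<n$. By Theorem \ref{main}~(1),
$$
0=q(c_0\exp(x))=q(c_0)+\langle x,q\rangle=\langle x,q\rangle .
$$
By (A1), this pairing identifies the degree $n$ part of $\Lie U_{dR}$ with the dual of $\mathcal H_n$ modulo products. Hence $q$ is a sum of products.
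\end{proof}

\subsection{The formulas of Selberg, Dixon and Zagier}
We end by checking that the identities treated in \cite{T} satisfy the hypotheses of Corollary \ref{cor}.

In the Selberg integral of $\prod x_j^{a-1}(1-x_j)^{b-1}\prod(x_j-x_l)^{2c}$, no boundary divisor is resonant. So $\rho=0$ in every dimension. Dixon's theorem evaluates a double integral, so $\rho\le2$. In both formulas the product of Gamma functions is a quotient of products of Beta integrals, up to a rational function. After clearing denominators, Corollary \ref{cor}~(1) applies to both.

Zagier's identity is resonant. We put
\begin{align*}
\sigma(z)&=\frac{\pi z}{\sin\pi z}=z\int_0^1u^z(1-u)^{-z}\frac{du}u,\\
\Psi(z)&=\sum_{r\ge1}\zeta(2r+1)z^{2r}=\frac z2\int_{[0,1]^2}(u^{-z}-u^z)\frac{du\,dv}{1-uv},\\
Y(a,b)&=\int_{[0,1]^3}u^a(1-u)^{b-a}v^{-a}(1-v)^{a-b}\frac{du\,dv\,dw}{1-uvw},
\end{align*}
and $\Psi^*(z)=\Psi(z)-\Psi(z/2)$. Expanding $1/(1-uvw)$ gives
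$$
\frac d{dz}\Big|_{z=0}\,{}_3F_2(a,-a,z;1+b,1-b;1)=-\frac{a^2\sigma(b)}{\sigma(a)\sigma(a-b)}\,Y(a,b).
$$
Zagier's evaluation \cite{Z} of the left hand side then takes the form
\begin{align*}
-a^2b\,\sigma(b)Y(a,b)={}&b\,\sigma(a-b)\sigma(a)\big(\Psi(a+b)+\Psi(a-b)-2\Psi(b)\big)\\
&-a\,\sigma(a-b)\sigma(b)\big(\Psi^*(a+b)-\Psi^*(a-b)\big).
\end{align*}
Put $a=2s_1$ and $b=2s_2$. All the integrals are then Selberg integrals with logarithmic forms, written in cubical coordinates. Each term is a homogeneous polynomial of degree four times a product of total dimension four. By Corollary \ref{cor}~(2), the identity is motivic and holds for every associator.

\begin{thebibliography}{BBKP}
\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[AK]{AK} K.~Aomoto, M.~Kita, \emph{Theory of hypergeometric functions}, Springer, 2011.
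\bibitem[Ay]{Ay} J.~Ayoub, \emph{Une version relative de la conjecture des p\'eriodes de Kontsevich--Zagier}, Ann. of Math. 181 (2015).
\bibitem[BBKP]{BBKP} T.~Bitoun, C.~Bogner, R.~P.~Klausen, E.~Panzer, \emph{Feynman integral relations from parametric annihilators}, Lett. Math. Phys. 109 (2019).
\bibitem[B]{B} F.~Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
\bibitem[BD]{BD} F.~Brown, C.~Dupont, \emph{Lauricella hypergeometric functions, unipotent fundamental groups of the punctured Riemann sphere, and their motivic coactions}, Nagoya Math. J. 249 (2023).
\bibitem[DG]{DG} P.~Deligne, A.~B.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[GL]{GL} O.~Gabber, F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).
\bibitem[H]{H} M.~Hirose, \emph{Confluence relations, Hoffman basis over $\Z_{(2)}$, and the Deligne--Drinfeld conjecture}, arXiv:2610.23719.
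\bibitem[HK]{HK} A.~Huber, G.~Kings, \emph{Polylogarithm for families of commutative group schemes}, J. Algebraic Geom. 27 (2018).
\bibitem[HM]{HM} A.~Huber, S.~M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem[HW]{HW} A.~Huber, G.~W\"ustholz, \emph{Transcendence and linear relations of 1-periods}, Cambridge Univ. Press, 2022.
\bibitem[IM]{IM} F.~Ivorra, S.~Morel, \emph{The four operations on perverse motives}, J. Eur. Math. Soc. 26 (2024).
\bibitem[J]{J} E.~Jacobsen, \emph{Malcev completions, Hodge theory, and motives}, preprint.
\bibitem[K]{K} N.~M.~Katz, \emph{Convolution and equidistribution}, Ann. of Math. Studies 180, 2012.
\bibitem[L]{L} Z.~Li, \emph{Another proof of Zagier's evaluation formula of the multiple zeta values $\zeta(2,\dots,2,3,2,\dots,2)$}, Math. Res. Lett. 20 (2013).
\bibitem[LMW]{LMW} Y.~Liu, L.~Maxim, B.~Wang, \emph{Mellin transformation, propagation, and abelian duality spaces}, Adv. Math. 335 (2018).
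\bibitem[LS]{LS} F.~Loeser, C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991); \emph{Caract\'erisation des $\mathcal D$-modules hyperg\'eom\'etriques irr\'eductibles sur le tore I, II}, C. R. Acad. Sci. Paris 312 (1991), 315 (1992).
\bibitem[O]{O} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint, 2026, github.com/openai/math.
\bibitem[T]{T} T.~Terasoma, \emph{Brown--Zagier relation for associators}, arXiv:1301.7474.
\bibitem[Te]{Te} L.~Terenzi, \emph{Tensor structure on perverse Nori motives}, preprint.
\bibitem[Tu]{Tu} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, preprint.
\bibitem[W]{W} T.~Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.
\bibitem[Z]{Z} D.~Zagier, \emph{Evaluation of the multiple zeta values $\zeta(2,\dots,2,3,2,\dots,2)$}, Ann. of Math. 175 (2012).
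\end{thebibliography}

\end{document}
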